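\documentclass[a4paper,10pt]{article}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Phase ordering from an arbitrarily small bias\\ for the stochastic Ising model on a regular tree}
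\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of the ferromagnetic Ising model on the $d$-regular tree, started from independent spins equal to $+1$ with probability $p$. When phases coexist, convergence to the plus phase was known provided the bias $p-1/2$ exceeds a positive constant depending on the model. We prove that every positive bias suffices, for all $d\geq3$ and in the whole range $1/(d-1)<\tanh\beta<1/\sqrt{d-1}$. More precisely, the law of the process converges to the minus, the free or the plus Gibbs measure according as $p<1/2$, $p=1/2$ or $p>1/2$. This trichotomy is false when $\tanh\beta>1/\sqrt{d-1}$. In an external field, a single value of $p$ separates the two pure phases. The proof treats the process as a bistable monotone system: it has only three possible limits, and two ordered orbits cannot both converge to the intermediate one.

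\vspace{0.2in}\noindent\textbf{Key words.} Stochastic Ising model, phase ordering, sharp threshold, monotone dynamical system, regular tree, factor of i.i.d.

\vspace{0.1in}\noindent\textbf{2020 Mathematics Subject Classification:} Primary: 60K35; Secondary: 82C20, 82C26, 37C65.
\end{abstract}

\section{Introduction}

We study the large-time behavior of the stochastic Ising model, or heat-bath Glauber dynamics, on the infinite $d$-regular tree. This is the Markov process on $\{-1,+1\}^V$ with generator
\begin{equation}\label{model}
\begin{dcases}
L\ph=\sum_{x\in V}(E_x\ph-\ph),\\
E_x\ph(\sigma)=\pi_x(\sigma)\,\ph(\sigma^{x,+})+(1-\pi_x(\sigma))\,\ph(\sigma^{x,-}),\\
\pi_x(\sigma)=\frac12+\frac12\tanh\Big(h+\beta\sum_{y\sim x}\sigma_y\Big).
\end{dcases}
\end{equation}
Here $V$ is the vertex set, $\beta>0$ is the inverse temperature, $h\in\R$ is the external field, and $\sigma^{x,\pm}$ is the configuration $\sigma$ with the spin at $x$ set to $\pm1$. The initial spins are independent and equal to $+1$ with probability $p$. We write $\mu^p_t$ for the law at time $t$. This describes a magnet that is cooled suddenly from infinite temperature, and the phase ordering problem is to determine which equilibrium it selects. For $h=0$ and $\beta$ above its critical value, the basic question is whether every $p>1/2$ leads to the plus phase $\mu^+$.

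On $\mathbb Z^d$ this is a classical open problem, see \cite[Chapter IV]{Lig}. Even at zero temperature, the results of Fontes, Schonmann and Sidoravicius \cite{FSS} and of Morris \cite{Mor} need $p$ close to $1$ or a dimension that is large in terms of $p$. On trees, the problem was taken up by Caputo and Martinelli \cite{CM}. Working on the rooted tree, they proved almost sure convergence to $\mu^+$, at a stretched exponential rate, when $p$ is close enough to $1$. They also proved it for a given $p>1/2$ when the degree and $\beta$ are large depending on $p$. More recently, Gheissari, Sly and Sohn \cite{GSS} obtained equilibration to the plus phase in time $O(\log n)$ on random $d$-regular graphs with $n$ vertices. They assume $d\geq7$, $\beta\gtrsim(\log d)/d$, and a bias of at least $\eps_d$, where $\eps_d\to0$ as $d\to\infty$.

In each of these results, once the graph and the temperature are fixed, the bias has to exceed a positive constant. At zero temperature such a restriction can be necessary: Howard \cite{How} showed that for $d=3$ the minus spins survive a small bias. To our knowledge, no pair $(d,\beta)$ with phase coexistence was known for which every $p>1/2$ leads to $\mu^+$.

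In this work we view the question as a threshold problem for a bistable system. Set
\begin{equation}\label{def:f}
\theta=\tanh\beta,\qquad F(\xi)=\frac12\log\frac{\cosh(\xi+\beta)}{\cosh(\xi-\beta)},\qquad f(\xi)=h+(d-1)F(\xi).
\end{equation}
The fixed points of $f$ parametrize the homogeneous Markov Gibbs measures. In the coexistence region there are three of them, and the middle one is repelling. Moreover the dynamics preserves order, and $p\mapsto\mu_0^p$ is an increasing family of initial data.

Griette and Herrera \cite{GH} met the same structure in the Gurtin--MacCamy population model with a bistable birth function, and our strategy is taken from their paper. They show that two distinct threshold values would produce two ordered solutions converging to the intermediate equilibrium. The difference of these solutions is positive and satisfies a renewal inequality whose kernel has mass larger than one. It therefore cannot tend to zero, and the threshold is unique.

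Two obstacles arise when this argument is carried over to \eqref{model}. First, the tree has uncountably many extremal Gibbs measures, all of them stationary, so it is not clear that only three limits can occur. Second, the difference of two ordered processes obeys no scalar equation. It is a random set of disagreements, and the environment seen from a disagreement need not be typical. We remove the first obstacle by a rigidity theorem for local functions of independent variables. We remove the second by applying Jensen's inequality to a positive linear system for the discrete gradient.

\subsection{Assumptions and main results}

Fix a vertex $o$. We write $|x|=\dist(o,x)$, we denote by $B_r(x)$ the ball of radius $r$ around $x$, and we put $B_r=B_r(o)$. A function is \emph{local} if it depends on finitely many spins, and convergence of measures means convergence of $\mu[\ph]=\int\ph\dd\mu$ for all local $\ph$. For a finite set $\Lambda$, the operator $E_\Lambda$ averages over the spins in $\Lambda$ with respect to the Ising measure given the other spins. A measure $\mu$ is \emph{Gibbs} if $\mu E_\Lambda=\mu$ for all finite $\Lambda$. It suffices to check this for single sites \cite{Geo}. Finally,
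\[
L_x=E_x-1,\qquad\nabla_x\ph(\sigma)=\ph(\sigma^{x,+})-\ph(\sigma^{x,-}),\qquad w_x=\pi_x(1-\pi_x).
\]

\begin{assumption}\label{as}
The degree satisfies $d\geq3$, and
\begin{enumerate}[label=(\roman*)]
\item $\theta<1/\sqrt{d-1}$;
\item the function $f$ has three fixed points $\xi^-<\xi^0<\xi^+$.
\end{enumerate}
\end{assumption}

Condition (i) says that the temperature is above the spin-glass, or Kesten--Stigum, point. For $h=0$, condition (ii) is the coexistence condition $\theta>1/(d-1)$.

\begin{proposition}\label{prop:eq}
For each fixed point $\xi$ of $f$ there is a Gibbs measure $\mu_\xi$ whose marginal on $B_r$, $r\geq1$, is proportional to
\begin{equation}\label{marg}
\exp\Big(\beta\sum_{\{u,v\}\subset B_r,\ u\sim v}\sigma_u\sigma_v+h\sum_{|u|<r}\sigma_u+\xi\sum_{|u|=r}\sigma_u\Big).
\end{equation}
It satisfies
\begin{equation}\label{cov}
\mu_\xi[\sigma_o]=\tanh(h+dF(\xi)),\qquad\Cov_{\mu_\xi}(\sigma_o,\sigma_z)=\Var_{\mu_\xi}(\sigma_o)\,F'(\xi)^{|z|}.
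\end{equation}
Under Assumption \ref{as}-(ii), $f$ has no other fixed point and $f'(\xi^0)>1$.
\end{proposition}

\begin{proof}
For $s=\pm1$, $\cosh(\xi+\beta s)$ is proportional to $e^{F(\xi)s}$. Summing out the outer spins therefore shows that the measures \eqref{marg} are consistent, and gives the mean. The resulting measure is a Markov chain on the tree, in which the conditional mean of a child of $u$ is $\tanh(\xi+\beta\sigma_u)=\text{const}+F'(\xi)\sigma_u$. This gives the covariance. Next,
\[
F'(\xi)=\frac{\sinh2\beta}{\cosh2\xi+\cosh2\beta}\in(0,\theta]
\]
is even and strictly decreasing in $|\xi|$. Hence $f(\xi)-\xi$ has at most three intervals of monotonicity. If it has three zeros, the middle one lies in the open interval where $f'>1$.
\end{proof}

We denote the three measures by $\mu^-,\mu^0,\mu^+$. The outer two are the minus and plus phases, and for $h=0$ the measure $\mu^0$ is the free measure. Our main result is the following.

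\begin{theorem}\label{th:main}
Let $d\geq3$, $h=0$ and $1/(d-1)<\tanh\beta<1/\sqrt{d-1}$. Then
\[
\lim_{t\to\infty}\mu_t^p=\begin{cases}\mu^-,&\text{if }p<1/2,\\ \mu^0,&\text{if }p=1/2,\\ \mu^+,&\text{if }p>1/2.\end{cases}
\]
\end{theorem}

The range of temperatures is optimal for this statement, except possibly for the endpoint $\tanh\beta=1/\sqrt{d-1}$. Beyond that point the second line is false, as we recall in the Appendix. We do not decide whether the first and third lines persist there. The sharpness of the transition does not depend on the spin-flip symmetry.

\begin{theorem}\label{th:field}
Let Assumption \ref{as} hold. For every $p\in[0,1]$, $\mu_t^p$ converges to one of $\mu^-,\mu^0,\mu^+$. Moreover, there is $p^*\in[0,1]$ such that the limit is $\mu^-$ for all $p<p^*$ and $\mu^+$ for all $p>p^*$.
\end{theorem}

On large finite graphs, it follows that any fixed bias is amplified to the spontaneous magnetization in a time independent of the size.

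\begin{corollary}\label{cor}
Let $d,h,\beta$ be as in Theorem \ref{th:main} and let $p>1/2$. Consider $d$-regular graphs with $n\to\infty$ vertices such that, for every $r$, the fraction of vertices whose $r$-ball is a tree tends to one. Then for every $\eps>0$ there is $T$ such that, for each $t\geq T$, the dynamics on these graphs satisfies
\[
\lim_{n\to\infty}\mathbb P\Big(\Big|\frac1n\sum_x\sigma_x(t)-\mu^+[\sigma_o]\Big|>\eps\Big)=0.
\]
In particular, this holds for random $d$-regular graphs.
\end{corollary}

Several tools come from earlier work. The free energy argument of Section \ref{sec:finite} is due to Holley \cite{Hol} and was extended to trees by Shriver \cite{Shr}. Lemma \ref{lem:factor} is a conditional version of the correlation bounds in \cite{BSV,BGHV}. Interpolating through partially shared randomness is an idea of Gamarnik and Sudan \cite{GS}, and Huang and Sellke \cite{HuS} use a related argument to show that algorithms miss stable optima of spin glasses. The operator of Section \ref{sec:lin} is a discrete analogue of that of Helffer and Sj\"ostrand \cite{HS}, and we bound its growth in the spirit of Donsker and Varadhan \cite{DV}.

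Section \ref{sec:prelim} collects the preliminary facts. Section \ref{sec:conv} shows that every orbit converges to one of the three equilibria. Section \ref{sec:thr} shows that at most one orbit converges to $\mu^0$. The main results are deduced in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting of the problem and comparison principle}

We use the graphical construction, see \cite{Lig}. Each vertex $x$ carries a label $\omega_x$, consisting of its initial spin, a Poisson clock of rate one, and a uniform variable in $[0,1]$ for each ring of the clock. At a ring, $\sigma_x$ becomes $+1$ if the uniform variable is less than $\pi_x$, and $-1$ otherwise. The labels are i.i.d., and $\sigma(t)$ is a function of them that commutes with all automorphisms of the tree. Let $P_t$ denote the semigroup.

Since $\pi_x$ is increasing, the construction preserves the order of configurations. Thus $\mu_t^p[\sigma_o]$ is nondecreasing in $p$, and $\nabla_xP_t\sigma_z\geq0$. If the clock at $x$ has not rung, the spin at $x$ keeps its initial value, so $\nabla_xP_t\sigma_x\geq2e^{-t}$.

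Information crosses a given path of length $k$ only if $k$ clocks ring in succession, which has probability at most $t^k/k!$. Hence, for all $A,T>0$,
\begin{equation}\label{speed}
\|\nabla_xP_t\sigma_z\|_\infty\leq C_{A,T}\,e^{-A\dist(x,z)},\qquad0\leq t\leq T.
\end{equation}
For the same reason, $\sigma_z(t)$ is determined by the labels in $B_r(z)$ with a probability that tends to one as $r\to\infty$. This is uniform over $d$-regular graphs, over $p$, and over $t\leq T$.

We also need the following Poincar\'e inequality. Fix an end of the tree, and call \emph{branch} a finite set consisting of a vertex and all its descendants up to some generation. There is an increasing sequence of branches that exhausts $V$.

\begin{lemma}[Martinelli, Sinclair and Weitz \cite{MSW}; see also \cite{BKMP}]\label{lem:gap}
Let $\theta<1/\sqrt{d-1}$ and $h\in\R$. There is $C_P$ such that, for every branch $\Lambda$, every boundary condition and every $\ph$,
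\[
E_\Lambda(\ph^2)-(E_\Lambda\ph)^2\leq C_P\sum_{x\in\Lambda}E_\Lambda\big(w_x(\nabla_x\ph)^2\big).
\]
\end{lemma}

The result in \cite{MSW} concerns complete $(d-1)$-ary trees with arbitrary boundary conditions. The spin above the top vertex of $\Lambda$ changes the measure by a bounded factor, and so it affects only $C_P$.

\subsection{Approximation by finite graphs}\label{sec:finite}

Fix a sequence of finite $d$-regular graphs whose girth tends to infinity \cite{ES}. Consider one of them, with $n$ vertices and Ising measure $\gamma$. Let $\nu_s=\rho_s\gamma$ be the law at time $s$ of the dynamics on this graph, started from independent spins with parameter $p$. By reversibility,
\begin{equation}\label{dirichlet}
\partial_s\rho_s=L\rho_s,\qquad\gamma[\ph\,L_y\psi]=-\gamma[w_y\nabla_y\ph\,\nabla_y\psi].
\end{equation}
If $\ph$ is a local function on the tree and $\ph_y$ is a copy of it centered at a vertex $y$ of the graph, then $\nu_s[\ph_y]\to\mu^p_s[\ph]$ as $n\to\infty$. The convergence is uniform in $y$, in $p$, and in bounded $s$. We measure the failure of detailed balance by
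\[
\eps_n(s)=\frac1n\sum_y\gamma\big[w_y|\nabla_y\rho_s|\big].
\]

\begin{lemma}\label{lem:diss}
We have $\int_0^\infty\eps_n(s)^2\dd s\leq C_0:=\log2+\beta d+2|h|$.
\end{lemma}

\begin{proof}
The entropy $\gamma[\rho_s\log\rho_s]$ lies in $[0,C_0n]$, because $\gamma(\sigma)\geq e^{-C_0n}$ for all $\sigma$. Its derivative is $-\sum_yI_y$, where $I_y=\gamma[w_y\nabla_y\rho_s\nabla_y\log\rho_s]$. For $a,b>0$ we have $(a-b)^2\leq(a+b)(a-b)\log(a/b)$. Also $w_y(\rho_s(\sigma^{y,+})+\rho_s(\sigma^{y,-}))\leq E_y\rho_s$, and the right-hand side has mean one. The Cauchy--Schwarz inequality gives $\gamma[w_y|\nabla_y\rho_s|]^2\leq I_y$. Hence $\eps_n^2\leq\frac1n\sum_yI_y$, and we integrate in time.
\end{proof}

\begin{proposition}\label{prop:gibbs}
Every limit point of $\mu_t^p$ as $t\to\infty$ is a Gibbs measure.
\end{proposition}

\begin{proof}
Let $\ph$ be local. By \eqref{dirichlet}, $|\frac1n\sum_y\nu_s[L_y\ph_y]|\leq2\|\ph\|_\infty\eps_n(s)$. Lemma \ref{lem:diss} and Fatou's lemma show that $s\mapsto\mu_s^p[L_o\ph]$ is square integrable on $(0,\infty)$. This function is Lipschitz, so it tends to zero. Thus every limit point $\mu$ satisfies $\mu E_o=\mu$, and the same holds at each vertex by invariance.
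\end{proof}

\subsection{Cavity formulation}

For directed edges we write $e'\to e$ if $e'=(u',u)$ and $e=(u,v)$ with $u'\neq v$. For a family $X=(X_e)$ of real numbers, set
\[
(BX)_e=\sum_{e'\to e}X_{e'},\qquad\Phi(X)_e=h+\sum_{e'\to e}F(X_{e'}).
\]
Let $S_k(e)$ be the set of the $(d-1)^k$ edges from which $e$ is reached in $k$ steps, so that $(B^kX)_e=\sum_{e'\in S_k(e)}X_{e'}$. Since $0<F'\leq\theta$,
\begin{equation}\label{lip}
|\Phi^k(X)-\Phi^k(X')|\leq\theta^kB^k|X-X'|.
\end{equation}
The \emph{cavity fields} of a configuration $\sigma$ are defined by
\[
X^0_{(u,v)}=h+\beta\sum_{u'\sim u,\ u'\neq v}\sigma_{u'},\qquad X^{R+1}=\Phi(X^R).
\]
They are local functions, bounded by $|h|+(d-1)\beta$. Let $1\leq r\leq R$. Summing out spins as in Proposition \ref{prop:eq}, we see that the law of $\sigma_{B_r}$ under $E_{B_R}$ is given by \eqref{marg}, with $\xi$ replaced at each $u$ by $X^{R-r}_{(u,\bar u)}$. Here $\bar u$ is the neighbor of $u$ closer to $o$.

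\begin{lemma}\label{lem:cavity}
Let $\mu$ be a Gibbs measure. As $R\to\infty$, $X^R_e$ converges almost surely and in $L^2(\mu)$ to a limit $X_e^\infty$. Suppose that all the $X^\infty_e$ are almost surely equal to one constant $\xi$. Then $f(\xi)=\xi$ and $\mu=\mu_\xi$. Moreover, $E_\Lambda\ph\to\mu[\ph]$ in $L^2(\mu)$ for every local $\ph$ as $\Lambda$ increases to $V$.
\end{lemma}

\begin{proof}
Let $e=(u,v)$, and let $\Lambda_R$ be the set of vertices on the $u$-side of $e$ within distance $R$ of $u$. Then $E_{\Lambda_R}\sigma_u=\tanh(X_e^R+\beta\sigma_v)$ is a reverse martingale in $R$, which gives the convergence. The limit satisfies $X^\infty=\Phi(X^\infty)$. If it is the constant $\xi$, then $f(\xi)=\xi$, and the description of $E_{B_R}$ above gives $E_{B_R}\ph\to\mu_\xi[\ph]$ almost surely. Taking expectations yields $\mu=\mu_\xi$. Along any increasing exhaustion, $E_\Lambda\ph$ converges to the conditional expectation of $\ph$ given the tail $\sigma$-field, and we have just seen that this is constant.
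\end{proof}

\subsection{Factors of independent labels}

Let $(\omega_x)_{x\in V}$ be i.i.d.\ labels. A \emph{factor} is a family $Y=(Y_e)$ of square integrable functions of the labels that commutes with all automorphisms. We write $\|Y\|=(\E Y_e^2)^{1/2}$, which does not depend on $e$.

Given $\tau\in[0,1]$, let $U$ be an independent random set containing each vertex independently with probability $\tau$. Let $\cG_\tau$ be the $\sigma$-field generated by $U$ and $(\omega_x)_{x\in U}$. Put $b_k=(k+2)(d-1)^{(k+1)/2}$.

\begin{lemma}\label{lem:factor}
Let $Y$ be a factor of the labels $(\omega_x,\mathbf 1_{x\in U})$ with $\E[Y_e\mid\cG_\tau]=0$. If the coefficients $a_{e'}$ are $\cG_\tau$-measurable and $|a_{e'}|\leq1$, then
\[
\Big\|\sum_{e'\in S_k(e)}a_{e'}Y_{e'}\Big\|_{L^2}\leq b_k\|Y\|.
\]
In particular, taking $\tau=0$, we have $\|B^k(Z-\E Z)\|\leq b_k\|Z-\E Z\|$ for every factor $Z$ of any i.i.d.\ labels.
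\end{lemma}

\begin{proof}
We first check that $B^k$ has norm at most $b_k$ on $\ell^2$ of the directed edges. Fix an end of the tree. A non-backtracking path with $k+1$ edges makes $i$ steps toward the end and then $k+1-i$ steps away from it, for some $0\leq i\leq k+1$. For given $i$, at most $(d-1)^{k+1-i}$ such paths have a given first edge, and at most $(d-1)^i$ have a given last edge. By Schur's test, $B^k$ is a sum of $k+2$ operators of norm at most $(d-1)^{(k+1)/2}$.

Conditionally on $\cG_\tau$, the labels outside $U$ are independent. Consider the corresponding Hoeffding decomposition
\[
Y_e=\sum_SY_{e,S},\qquad Y_{e,S}=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\,\E[Y_e\mid\cG_\tau,(\omega_x)_{x\in S'}].
\]
Here $S$ runs over the finite subsets of $V$, and $Y_{e,\emptyset}=0$ by assumption. Terms with different $S$ are orthogonal given $\cG_\tau$. With $N_{e,S}=\|Y_{e,S}\|_{L^2}$, it follows that
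\[
\Big\|\sum_{e'}a_{e'}Y_{e'}\Big\|_{L^2}^2=\sum_S\Big\|\sum_{e'}a_{e'}Y_{e',S}\Big\|_{L^2}^2\leq\sum_S(B^kN_{\cdot,S})_e^2.
\]
For any automorphism-invariant function $\psi(e,S)\geq0$, the mass transport principle gives
\[
\sum_{S\neq\emptyset}\psi(e,S)=\frac1d\sum_{S\ni o}\frac1{|S|}\sum_{e'}\psi(e',S).
\]
Apply this to $\psi=(B^kN_{\cdot,S})_e^2$ and to $\psi=N_{e,S}^2$, and use the $\ell^2$ bound for each $S$. We obtain $\sum_S(B^kN_{\cdot,S})_e^2\leq b_k^2\sum_SN_{e,S}^2=b_k^2\|Y\|^2$.
\end{proof}

\section{Convergence to the steady states}\label{sec:conv}

The equation $X=\Phi(X)$ has many nonconstant solutions. The next result shows that a factor cannot approximate any of them.

\begin{proposition}\label{prop:rigid}
Let $\theta<1/\sqrt{d-1}$. There are $\eps_0,K>0$ such that every factor $X$ with $\|X-\Phi(X)\|<\eps_0$ satisfies
\[
\|X-\E X\|\leq K\|X-\Phi(X)\|.
\]
\end{proposition}

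\begin{proof}
Put $\eps=\|X-\Phi(X)\|$ and $\alpha_k=\theta^kb_k$, so that $\alpha_k\to0$. We denote by $C_k$ a sufficiently large constant depending only on $k,d,\beta$. By \eqref{lip}, $\|X-\Phi^k(X)\|\leq C_k\eps$. For $\tau\in[0,1]$ set
\[
\bar X=\E[X\mid\cG_\tau],\qquad Y=X-\bar X,\qquad\eta=\eta(\tau)=\|Y\|.
\]
If $X_e=\sum_SX_{e,S}$ is the unconditional Hoeffding decomposition, then
\[
\eta(\tau)^2=\sum_{S\neq\emptyset}(1-\tau^{|S|})\,\E X_{e,S}^2.
\]
Thus $\eta$ is continuous, $\eta(1)=0$ and $\eta(0)=\|X-\E X\|$.

\emph{Step 1: $Y$ is not concentrated on a rare event.} Let $j\geq1$ and $Z=X-\Phi^j(\bar X)$. By \eqref{lip},
\[
|Z|\leq|X-\Phi^j(X)|+\theta^jB^j|Y|\leq C_j\eta+W_0,
\]
where
\[
W_0=|X-\Phi^j(X)|+\theta^j\big|B^j(|Y|-\E|Y|)\big|.
\]
The last assertion of Lemma \ref{lem:factor} gives $\|W_0\|\leq C_j\eps+\alpha_j\eta$. Since $Y=Z-\E[Z\mid\cG_\tau]$, we get $|Y|\leq2C_j\eta+W$, where $W=W_0+\E[W_0\mid\cG_\tau]$. Distinguishing whether or not $W\leq2C_j\eta$, we find $\min(|Y|,Y^2)\leq16C_j^2\eta^2+2W$. Therefore
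\begin{equation}\label{ui}
\|\min(|Y|,Y^2)\|\leq16C_j^2\eta^2+4C_j\eps+4\alpha_j\eta.
\end{equation}

\emph{Step 2: linearization.} The first and second derivatives of $\Phi^k$ are bounded. Hence
\[
\Big|\Phi^k(X)_e-\Phi^k(\bar X)_e-\theta^k\sum_{e'\in S_k(e)}a_{e'}Y_{e'}\Big|\leq C_k\sum_{e'\in S_k(e)}\min(|Y_{e'}|,Y_{e'}^2),
\]
where $\theta^ka_{e'}$ is the partial derivative of $\Phi^k(\cdot)_e$ at $\bar X$. The $a_{e'}$ are $\cG_\tau$-measurable and lie in $[0,1]$. Now $\bar X$ is the best $\cG_\tau$-measurable approximation of $X$ in $L^2$. So Lemma \ref{lem:factor} yields
\[
\eta\leq\|X-\Phi^k(\bar X)\|\leq C_k\eps+\alpha_k\eta+C_k\|\min(|Y|,Y^2)\|.
\]
Choose $k$ with $\alpha_k\leq1/4$, and then $j$ with $4C_k\alpha_j\leq1/4$. Inserting \eqref{ui}, we obtain a constant $K_0=K_0(d,\beta)$ such that
\begin{equation}\label{dich}
\eta(\tau)\leq K_0\big(\eta(\tau)^2+\eps\big)\qquad\text{for all }\tau\in[0,1].
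\end{equation}

\emph{Step 3: continuity.} If $\eps<\eps_0:=1/(4K_0^2)$, then \eqref{dich} excludes the value $\eta(\tau)=1/(2K_0)$. Since $\eta(1)=0$, we must have $\eta(0)<1/(2K_0)$. Then \eqref{dich} gives $\eta(0)\leq2K_0\eps$.
\end{proof}

\begin{theorem}\label{th:conv}
Let Assumption \ref{as} hold. For every $p\in[0,1]$, $\mu_t^p$ converges to some $\mu\in\{\mu^-,\mu^0,\mu^+\}$. This limit satisfies $E_\Lambda\ph\to\mu[\ph]$ in $L^2(\mu)$ for every local $\ph$ as $\Lambda$ increases to $V$.
\end{theorem}

\begin{proof}
Let $\mu$ be the limit of $\mu^p_t$ along a sequence $t_l\to\infty$. It is invariant under automorphisms, and it is Gibbs by Proposition \ref{prop:gibbs}. By Lemma \ref{lem:cavity},
\[
\delta_R:=\|X_e^R-X_e^{R+1}\|_{L^2(\mu)}\to0.
\]
Fix $R$ with $\delta_R<\eps_0$. The cavity fields $X^R$ of $\sigma(t_l)$ form a factor, and $\Phi(X^R)=X^{R+1}$. We apply Proposition \ref{prop:rigid} for large $l$ and let $l\to\infty$. Since the functions involved are local, we get $\Var_\mu(X_e^R)\leq K^2\delta_R^2$. Letting $R\to\infty$ shows that $X_e^\infty$ is almost surely constant, and by invariance the constant does not depend on $e$. Lemma \ref{lem:cavity} now gives $\mu\in\{\mu^-,\mu^0,\mu^+\}$, together with the last assertion.

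By \eqref{cov} the three measures have distinct magnetizations. The continuous function $t\mapsto\mu_t^p[\sigma_o]$ has at most three limit points, so it converges. Hence $\mu_t^p$ has a single limit point.
\end{proof}

\section{The threshold set}\label{sec:thr}

Throughout this section Assumption \ref{as} is in force. The \emph{threshold set} is
\[
\mathcal S=\{p\in[0,1]\colon\mu_t^p\to\mu^0\}.
\]
By monotonicity in $p$ and Theorem \ref{th:conv}, it is an interval. We show that it contains at most one point.

\subsection{The linearized equation}\label{sec:lin}

A \emph{field} is a family $G=(G_x)$ of functions such that $G_x$ does not depend on $\sigma_x$. The main example is $\nabla\ph=(\nabla_x\ph)$.

Let $x\neq y$, and freeze all the other spins. Let $q_{ab}$ be the conditional Ising probability that $(\sigma_x,\sigma_y)=(a,b)$, and put
\[
\kappa_x^b=\Big(\frac1{q_{+b}}+\frac1{q_{-b}}\Big)^{-1},\qquad\kappa_y^a=\Big(\frac1{q_{a+}}+\frac1{q_{a-}}\Big)^{-1},\qquad Q=\sum_{a,b}\frac1{q_{ab}}.
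\]
Note that $Q=1/\kappa_x^++1/\kappa_x^-=1/\kappa_y^++1/\kappa_y^-$. Define
\[
\lambda_{xy}=\frac1{Q\kappa_x^-}\in(0,1),\qquad E_y^x\ph=\lambda_{xy}\,\ph(\sigma^{y,+})+(1-\lambda_{xy})\,\ph(\sigma^{y,-}).
\]
Exchanging the roles of $x$ and $y$ defines $\lambda_{yx}=1/(Q\kappa_y^-)$ and $E_x^y$. Finally, set
\begin{equation}\label{def:A}
(\cA G)_x=-G_x+\sum_{y\neq x}(E_y^xG_x-G_x)+\sum_{y\sim x}(\nabla_x\pi_y)\,E_x^yG_y.
\end{equation}

On a finite graph, a field is a function $i\mapsto G_i$ of the \emph{states} $i=(x,\sigma_{V\setminus\{x\}})$, and $\cA$ is a matrix $(A_{ij})$. Its nonzero off-diagonal entries correspond to two kinds of \emph{moves}. A \emph{flip} changes one spin $\sigma_y$ with $y\neq x$. A \emph{hop} replaces $x$ by a neighbor $y$ and keeps all spins outside $\{x,y\}$. We put
\[
\kappa_i=\big(\gamma(\sigma^{x,+})+\gamma(\sigma^{x,-})\big)\,w_x(\sigma),\qquad\text{so that}\qquad\sum_i\kappa_iG_i=\sum_x\gamma[w_xG_x].
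\]

\begin{lemma}\label{lem:A}
We have $\nabla L\ph=\cA\nabla\ph$, and $E_y^x=E_y$ when $y\not\sim x$. On a finite graph, $A_{ij}\geq0$ for $i\neq j$, and $\kappa_iA_{ij}=\kappa_jA_{ji}$.
\end{lemma}

\begin{proof}
Let $\pi_y^a$ be the value of $\pi_y$ when $\sigma_x=a$. Then $\pi_y^a=\kappa_y^a/q_{a-}$, and so
\begin{equation}\label{convex}
(1-\lambda_{yx})\pi_y^++\lambda_{yx}\pi_y^-=\frac1Q\Big(\frac1{q_{+-}}+\frac1{q_{--}}\Big)=\lambda_{xy}.
\end{equation}
If $y\not\sim x$, then $\pi_y^+=\pi_y^-$, whence $\lambda_{xy}=\pi_y$.

Let $G=\nabla\ph$. Write $G_x^b$ for the value of $G_x$ at $\sigma_y=b$, and $G_y^a$ for the value of $G_y$ at $\sigma_x=a$. From $E_y\ph=\ph(\sigma^{y,-})+\pi_yG_y$ we get
\[
\nabla_xE_y\ph=G_x^-+\pi_y^+G_y^+-\pi_y^-G_y^-.
\]
Add $\lambda_{xy}(G_x^+-G_x^--G_y^++G_y^-)$, which is zero, and use \eqref{convex}:
\[
\nabla_xE_y\ph=E_y^xG_x+(\pi_y^+-\lambda_{xy})G_y^++(\lambda_{xy}-\pi_y^-)G_y^-=E_y^xG_x+(\nabla_x\pi_y)E_x^yG_y.
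\]
Together with $\nabla_xL_x\ph=-G_x$, this proves the first identity. The off-diagonal entries are nonnegative because $\nabla_x\pi_y\geq0$.

Up to a common factor depending only on the frozen spins, $\kappa_i$ equals $\kappa_x^b$ for the state $(x,\sigma_y=b)$ and $\kappa_y^a$ for the state $(y,\sigma_x=a)$. For flips, the symmetry is the identity $\kappa_x^-\lambda_{xy}=1/Q=\kappa_x^+(1-\lambda_{xy})$. For the hop from $(x,\sigma_y=b)$ to $(y,\sigma_x=a)$, the product $\kappa_iA_{ij}$ is
\[
\kappa_x^b\,(\pi_y^+-\pi_y^-)\,\frac{\kappa_y^a}{\kappa_y^++\kappa_y^-}=\frac{\kappa_x^b\kappa_y^a}{Q}\Big(\frac1{q_{+-}q_{-+}}-\frac1{q_{++}q_{--}}\Big),
\]
which is symmetric in the two sites.
\end{proof}

\subsection{Instability of the intermediate state}

For a field $g$ on the tree that commutes with automorphisms, which we call \emph{invariant}, set
\[
\cQ(g)=\mu^0[w_o\,g_o\,(\cA g)_o].
\]
We now convert the inequality $f'(\xi^0)>1$ into a local certificate of instability.

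\begin{proposition}\label{prop:test}
Suppose that $\mathcal S\neq\emptyset$. There are $R\geq1$ and a positive invariant field $g$ such that $g_o$ depends only on the spins in $B_{R+1}$,
\begin{equation}\label{normal}
E_{B_R}(w_og_o^2)=1\qquad\text{and}\qquad\cQ(g)>0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a growing solution.} Let $Y^t_x=\sum_z\nabla_xP_t\sigma_z$. All terms are nonnegative, $Y^t\geq2e^{-t}$ and $Y^0=2$. By \eqref{speed}, the series converges uniformly. Also, $\nabla_y\nabla_oP_t\sigma_z$ is bounded by a constant times $e^{-A\max(|z|,\dist(y,z))}$ for every $A$, and this maximum is at least $(|y|+|z|)/3$. Summing over $z$, we obtain
\begin{equation}\label{quasi}
\|\nabla_yY_o^t\|_\infty\leq C_{A,T}\,e^{-A|y|}\qquad\text{for all }A>0\text{ and }t\leq T.
\end{equation}
These bounds allow us to sum the identity of Lemma \ref{lem:A} term by term. Thus $\partial_tY^t=\cA Y^t$, and
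\[
\frac{\mathrm d}{\mathrm dt}\mu^0[w_o(Y_o^t)^2]=2\cQ(Y^t).
\]

We claim that $\cQ(Y^t)>0$ for some $t$. Otherwise $\mu^0[w_o(Y_o^t)^2]\leq1$, and so $\mu^0[w_oY_o^t]\leq1/2$, for all $t$. By reversibility,
\[
\Cov_{\mu^0}(\sigma_o,\sigma_z)=\Cov_{\mu^0}(\sigma_o,P_T\sigma_z)+2\int_0^T\mu^0[w_o\nabla_oP_t\sigma_z]\dd t.
\]
Since $\mathcal S\neq\emptyset$, the last assertion of Theorem \ref{th:conv} applies to $\mu^0$. Integrating Lemma \ref{lem:gap} against $\mu^0$ and letting the branch increase to $V$, we see that $P_t$ has spectral gap at least $1/C_P$ in $L^2(\mu^0)$. Summing over $|z|=k$ and using \eqref{cov} gives
\[
\Var_{\mu^0}(\sigma_o)\,f'(\xi^0)^k\leq d(d-1)^{k-1}e^{-T/C_P}+T.
\]
For $T=C_Pk\log(d-1)$, the right-hand side grows linearly in $k$. This contradicts $f'(\xi^0)>1$ and proves the claim.

\emph{Step 2: localization.} By \eqref{def:A}, $\cQ$ is continuous on invariant fields for the norm $\|G_o\|_\infty+\sum_y\|\nabla_yG_o\|_\infty$. Take $t$ as in Step 1, and define $G_o$ by evaluating $Y_o^t$ after setting all spins outside $B_r$ to $+1$. By \eqref{quasi}, $G\to Y^t$ in this norm as $r\to\infty$. We fix $r\geq1$ with $\cQ(G)>0$.

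\emph{Step 3: normalization.} For $R>r$, put
\[
N_x=E_{B_R(x)}(w_xG_x^2),\qquad g_x=G_x/\sqrt{N_x}.
\]
Then the first relation in \eqref{normal} holds. The function $N_o$ depends only on the spins at distance $R+1$, and it stays between two positive constants independent of $R$. By Theorem \ref{th:conv}, it converges in $L^2(\mu^0)$ to $c=\mu^0[w_oG_o^2]$.

Expand $\cQ(g)$ according to \eqref{def:A}. The first term and the finitely many terms with $|y|\leq r$ add up to a quantity that tends to $\cQ(G)/c$. The only other nonzero terms have $|y|=R+1$, and each of them equals $-\mu^0[w_ow_y(\nabla_yg_o)^2]$. Now $N_o$ is a fixed Lipschitz function of finitely many cavity fields $X^{R-r}_e$. So \eqref{lip} gives $|\nabla_yg_o|\leq C\theta^R$. The sum of these terms is therefore $O((\theta^2(d-1))^R)$, which tends to zero. Hence $\cQ(g)>0$ for large $R$.
\end{proof}

\subsection{The sharp threshold property}

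Fix $g$ and $R$ as in Proposition \ref{prop:test}. By invariance, $g$ defines a field on every $d$-regular graph of large girth. We consider the local function
\[
\ell_x=E_{B_R(x)}\big(w_x\,g_x\,(\cA g)_x\big),\qquad\text{for which}\quad\mu^0[\ell_o]=\cQ(g)>0.
\]
On the graphs of Section \ref{sec:finite}, let $M=\sum_x\sigma_x$ and $m_n(t,p)=\nu_t[M]/n$. The next estimate takes the place of the renewal inequality in \cite{GH}.

\begin{proposition}\label{prop:growth}
Let $I\subset(0,1)$ be compact. There is $C$ such that, for all large $n$, all $p\in I$ and all $t\geq0$,
\[
\log\partial_pm_n(t,p)\geq\int_0^t\frac1n\sum_x\nu_s[\ell_x]\dd s-C(1+\sqrt t).
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $d,\beta,h,g,R$ and $I$. Let $G(s)=\nabla P_{t-s}M$. This field is positive, $G(t)=2$, and $\partial_sG=-\cA G$. Put $u=G/g$ and $\Lambda_x=B_R(x)$, and define
\[
\Theta_x=E_{\Lambda_x}(w_xg_x^2\log u_x),\qquad\Psi(s)=\sum_x\nu_s[\Theta_x].
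\]
By \eqref{normal}, $\Theta_x$ is a weighted average of values of $\log u_x$.

\emph{Step 1: the endpoints.} Clearly $\Psi(t)\geq-Cn$. The product measure $\nu_0$ satisfies $\nu_0E_{\Lambda_x}\leq C\nu_0$, and $n\,\partial_pm_n=\sum_x\nu_0[G_x(0)]$ by Russo's formula. So Jensen's inequality gives
\[
\frac{\Psi(0)}n\leq\log\Big(\frac1n\sum_x\nu_0\big[E_{\Lambda_x}(w_xg_xG_x(0))\big]\Big)\leq C+\log\partial_pm_n(t,p).
\]
By Lemma \ref{lem:diss}, $\int_0^t\eps_n\dd s\leq\sqrt{C_0t}$. It is therefore enough to prove
\begin{equation}\label{goal}
-\Psi'(s)\geq\sum_x\nu_s[\ell_x]-Cn\,\eps_n(s).
\end{equation}

\emph{Step 2: the derivative.} For a state $i$ with site $x$, let $\rho_i$ be the value of $E_{\Lambda_x}\rho_s$ at $i$. For each move $(i,j)$ put
\[
r_{ij}=u_j/u_i,\qquad c_{ij}=\kappa_iA_{ij}g_ig_j.
\]
By Lemma \ref{lem:A}, $c_{ij}=c_{ji}\geq0$. We have $\Psi=\sum_i\kappa_ig_i^2\rho_i\log u_i$ and
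\[
-\partial_s\log u_i=\frac{(\cA G)_i}{G_i}=\frac{(\cA g)_i}{g_i}+\sum_{j\neq i}A_{ij}\frac{g_j}{g_i}(r_{ij}-1).
\]
Consequently
\begin{equation}\label{deriv}
-\Psi'=\sum_x\nu_s[\ell_x]+\sum_{(i,j)}c_{ij}\rho_i(r_{ij}-1)-\sum_{x,y}\nu_s[L_y\Theta_x].
\end{equation}
In the last sum, the terms with $y\in\Lambda_x$ vanish. Call a flip of $\sigma_y$ from a state with site $x$ \emph{far} if $\dist(x,y)>R+1$. Call all other moves \emph{near}. Both classes are closed under reversal.

\emph{Step 3: far moves.} If $\dist(x,y)>R+1$, then $L_y$ commutes with $E_{\Lambda_x}$ and with multiplication by $w_xg_x^2$. Hence $\nu_s[L_y\Theta_x]=\sum c_{ij}\rho_i\log r_{ij}$, where the sum is over the flips of $\sigma_y$ from states with site $x$. Since $\log r\leq r-1$, the total contribution of far moves to \eqref{deriv} is nonnegative.

\emph{Step 4: near moves.} For $r\geq1$ and $\rho,\rho'\geq0$,
\[
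\rho(r-1)+\rho'\Big(\frac1r-1\Big)=\rho\Big(r+\frac1r-2\Big)+(\rho-\rho')\Big(1-\frac1r\Big)\geq\rho(r-2)_+-|\rho-\rho'|.
\]
Pairing each near move with its reversal, we get
\[
\sum_{\text{near}}c_{ij}\rho_i(r_{ij}-1)\geq D-\sum_{\text{near}}c_{ij}|\rho_i-\rho_j|,\qquad D:=\sum_{\text{near}}c_{ij}\rho_i(r_{ij}-2)_+.
\]
For a near move from the site $x$, both $\rho_i$ and $\rho_j$ are averages of $\rho_s$ over configurations that agree with $i$ outside $B_{R+1}(x)$. These configurations are boundedly many and have comparable weights under $\gamma$. Moreover, $|\rho_i-\rho_j|$ is at most the sum of $|\nabla_z\rho_s|$ over all of them and over $z\in B_{R+1}(x)$. It follows that
\begin{equation}\label{near}
\sum_{\text{near}}c_{ij}\rho_i(r_{ij}-1)\geq D-Cn\,\eps_n(s).
\end{equation}

\emph{Step 5: boundary terms.} It remains to bound $\nu_s[L_y\Theta_x]$ from above when $\dist(x,y)=R+1$. Fix the spins $\zeta$ outside $\Lambda_x\cup\{y\}$. Then $\Theta_x$ takes two values $\Theta^\pm$, according to $\sigma_y$. Write $\nu_s(\zeta,a)$ for the probability of $\zeta$ together with $\sigma_y=a$. The contribution of $\zeta$ to $\nu_s[L_y\Theta_x]$ is
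\[
J(\zeta)\,(\Theta^{-a}-\Theta^a),
\]
where $J(\zeta)\geq0$ is the net probability flux from $\sigma_y=a$ to $\sigma_y=-a$, and $a=a(\zeta)$ is chosen to make this flux nonnegative. All rates are at most one, and the net flux of a single flip of $\sigma_y$ from $+1$ to $-1$ is $(\gamma(\sigma^{y,+})+\gamma(\sigma^{y,-}))w_y\nabla_y\rho_s$. Therefore
\begin{equation}\label{flux}
J(\zeta)\leq\nu_s(\zeta,a),\qquad\sum_\zeta J(\zeta)\leq\gamma\big[w_y|\nabla_y\rho_s|\big].
\end{equation}

Let $\mathcal M$ be the set of flips of a spin in $(\Lambda_x\setminus\{x\})\cup\{y\}$ that start from a state with site $x$, outer spins $\zeta$ and $\sigma_y=a$. It has a bounded number of elements, all of them near moves. Each of these starting states is joined to each corresponding state with $\sigma_y=-a$ by distinct moves of $\mathcal M$: first adjust the spins in $\Lambda_x$, then flip $\sigma_y$. As $\Theta^\pm$ are averages of $\log u_x$,
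\[
\Theta^{-a}-\Theta^a\leq\sum_{(i,j)\in\mathcal M}(\log r_{ij})_+.
\]
For $(i,j)\in\mathcal M$ we have $\rho_i=\nu_s(\zeta,a)/\gamma(\zeta,a)$ and $c_{ij}\geq\gamma(\zeta,a)/C$. So \eqref{flux} gives $J(\zeta)\leq Cc_{ij}\rho_i$. For every $\delta>0$ there is $K_\delta$ with $(\log r)_+\leq K_\delta+\delta(r-2)_+$ for all $r>0$. Thus
\[
J(\zeta)(\Theta^{-a}-\Theta^a)\leq CK_\delta J(\zeta)+C\delta\sum_{(i,j)\in\mathcal M}c_{ij}\rho_i(r_{ij}-2)_+.
\]
A given move belongs to $\mathcal M$ for a bounded number of triples $(x,y,\zeta)$. Summing, using \eqref{flux}, and fixing $\delta$ small enough, we arrive at
\[
\sum_{\dist(x,y)=R+1}\nu_s[L_y\Theta_x]\leq D+Cn\,\eps_n(s).
\]
Combined with \eqref{deriv}, Step 3 and \eqref{near}, this proves \eqref{goal}.
\end{proof}

\begin{theorem}\label{th:sharp}
The set $\mathcal S$ contains at most one point.
\end{theorem}

\begin{proof}
Otherwise $\mathcal S$ contains a compact interval $I\subset(0,1)$ of positive length. Since $|m_n|\leq1$, we have $\int_I\partial_pm_n(t,p)\dd p\leq2$. We insert Proposition \ref{prop:growth} and let $n\to\infty$ with $t$ fixed, which gives
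\[
\int_I\exp\Big(\int_0^t\mu_s^p[\ell_o]\dd s-C(1+\sqrt t)\Big)\dd p\leq2.
\]
For each $p\in I$, $\mu_s^p[\ell_o]\to\cQ(g)>0$ as $s\to\infty$. So the integrand tends to $+\infty$ with $t$ at every point of $I$. This contradicts Fatou's lemma.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:field}]
Convergence is Theorem \ref{th:conv}. The limiting magnetization is nondecreasing in $p$, and by \eqref{cov} the magnetizations of $\mu^-,\mu^0,\mu^+$ are strictly ordered. Let $p^*$ be the supremum of the values of $p$ with limit $\mu^-$, or $p^*=0$ if there are none. The limit is $\mu^-$ for $p<p^*$. If some $p>p^*$ had limit $\mu^0$, then $(p^*,p]\subset\mathcal S$, contrary to Theorem \ref{th:sharp}. Hence the limit is $\mu^+$ for all $p>p^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $h=0$, the function $f$ is odd and bounded, and $f'(0)=(d-1)\theta>1$. So Assumption \ref{as} holds, with $\xi^0=0$. By spin-flip symmetry, $\mu_t^{1/2}[\sigma_o]=0$ for all $t$. The limit for $p=1/2$ is therefore $\mu^0$. This forces $p^*=1/2$ in Theorem \ref{th:field}.
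\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $t$. Up to an error that is uniformly small for large $r$, the spin $\sigma_x(t)$ is a function of the labels in $B_r(x)$. Hence the mean of $\frac1n\sum_x\sigma_x(t)$ converges to $\mu_t^p[\sigma_o]$, and its variance tends to zero. By Theorem \ref{th:main}, we can choose $T$ so that $|\mu_t^p[\sigma_o]-\mu^+[\sigma_o]|<\eps/2$ for $t\geq T$. Random regular graphs satisfy the hypothesis in probability, which is enough for this argument.
\end{proof}

By the comparison principle, the convergence to $\mu^+$ in Theorem \ref{th:main} extends to every initial law that stochastically dominates a product measure with $p>1/2$.

Three questions are left open. Our argument gives no rate of convergence, whereas \cite{CM,GSS} do in their regimes. For $h\neq0$, we have not identified which of the three measures is the limit at $p=p^*$. Finally, we do not know whether every positive bias leads to $\mu^+$ when $\tanh\beta\geq1/\sqrt{d-1}$. The Appendix shows that, beyond this value, the unbiased process has limit points other than the three homogeneous measures, so a different description of the threshold set would be needed.

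\appendix
\section{Failure of the trichotomy beyond the Kesten--Stigum point}

Let $h=0$ and $\theta>1/\sqrt{d-1}$. We recall why $\mu^0$ is not a limit point of $\mu_t^p$ for any $p$. This is a known obstruction for factors of i.i.d.\ labels, see \cite{Lyo,BSV}.

Apply Lemma \ref{lem:factor} to the factor $Z_{(u,v)}=\sigma_u(t)$. The Cauchy--Schwarz inequality gives $\Cov(Z_e,(B^kZ)_e)\leq b_k$ for all $t$ and $k$. This bound passes to every limit point. Under $\mu^0$, however, \eqref{cov} shows that the same covariance equals $((d-1)\theta)^k$, which exceeds $b_k$ for large $k$. For $p=1/2$ the magnetization is zero at all times, so $\mu^\pm$ are not limit points either.

\end{document}
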